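\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathbb H}
\newcommand{\CC}{\mathbb C}
\newcommand{\hC}{\widehat{\mathbb C}}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sM}{\mathsf M}
\newcommand{\sW}{\mathsf W}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
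\newcommand{\crad}{\operatorname{crad}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\tip}{\operatorname{tip}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}

\title[Fisher's Law for the Continuum Self-Avoiding Walk]{An Isolated Mass and Fisher's Law for the Continuum Self-Avoiding Walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Whole-plane $\SLE_{8/3}$ with its natural length is the conjectural scaling limit of the planar self-avoiding walk with free ends. We prove that the massive two-point function of this curve is a constant multiple of $K_0(m|z|)$, up to an exponentially small relative error. We deduce the law predicted by Fisher and by McKenzie and Moore: the ends of the curve of unit length are more than $r$ apart with probability asymptotic to $Cr^{-11/8}\exp(-\frac{27}{256}m^4r^4)$.
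\end{abstract}

\maketitle

\section{Introduction}

For $z\in\CC\setminus\{0\}$, let $\PP^z$ be the law of whole-plane $\SLE_{8/3}$ from $0$ to $z$. Let $\ell$ be the natural length of the curve, that is, its $4/3$-dimensional Minkowski content \cite{LR}. According to the predictions of \cite{LSWsaw}, the critically weighted self-avoiding walk from $0$ to $z$ scales to the measure $\sW(z)=|z|^{-5/24}\PP^z$. Its massive two-point function is
\[
 G_s(z)=\int e^{-s\ell}\,d\sW(z),\qquad s>0.
\]

Let $\xi$ have the law of $\ell$ under $\PP^1$. By scaling, the image of $\int\sW(z)\,d^2z$ under $\ell$ is a multiple of $l^{11/32}\,dl$. Given $\ell=l$, the endpoint has the law of $l^{3/4}X$, where $X$ is rotation invariant and
\begin{equation}\label{eq:X}
 \EE f(|X|)=\frac{\EE[\xi^{-43/32}f(\xi^{-3/4})]}{\EE[\xi^{-43/32}]}.
\end{equation}
The denominator is a multiple of $\int G_1(z)\,d^2z$, which is finite by Theorem \ref{thm:mass} below. Thus $X$ is the end-to-end vector of the continuum walk of unit length.

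The shape of this distribution is a classical problem of polymer physics. Fisher \cite{Fisher} predicted its stretched-exponential decay. McKenzie and Moore \cite{MM} found the power in front by assuming that the two-point function has Ornstein--Zernike form; see \cite{CCP} for an account. With the planar exponents of Nienhuis \cite{Nienhuis}, the predicted profile is
\begin{equation}\label{eq:profile}
 \mathrm{const}\cdot|z|^{5/8}\exp(-\beta|z|^4),\qquad |z|\to\infty.
\end{equation}

Ornstein--Zernike asymptotics for the lattice walk at a fixed subcritical fugacity are due to Chayes and Chayes \cite{CC} and Ioffe \cite{Ioffe}. They are not uniform up to the critical point. Near-critical versions were obtained for the planar random-cluster model in \cite{DM}, and the exponent $3/4$ and the near-critical correlation scale of the honeycomb walk in \cite{OAI}. For SLE, the closest result is due to Holden and Yuan \cite{HY}. At $\kappa=8/3$ it says that two-sided whole-plane SLE reaches distance $r$ within natural time $1$ with probability between $e^{-Cr^4}$ and $e^{-cr^4}$ for large $r$. The opposite tail of the length is studied in \cite{ZhanExp}.

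We prove the Ornstein--Zernike hypothesis and the tail that it predicts. Let $K_0$ be the modified Bessel function.

\begin{theorem}\label{thm:mass}
There are constants $m,A,\delta\in(0,\infty)$ such that, whenever $s^{3/4}|z|\ge1$,
\[
 G_s(z)=A\,s^{5/32}K_0\bigl(ms^{3/4}|z|\bigr)\Bigl(1+O\bigl(e^{-\delta s^{3/4}|z|}\bigr)\Bigr).
\]
\end{theorem}

In particular, the Fourier transform of $G_1$ is $2\pi A/(k_1^2+k_2^2+m^2)$ plus a function analytic for $|\Im k|<m+\delta$. So the mass $m$ is an isolated simple pole.

\begin{theorem}\label{thm:fisher}
Put $\beta=27m^4/256$. There is a constant $C\in(0,\infty)$ such that
\[
 \PP\{|X|>r\}\sim C\,r^{-11/8}\exp(-\beta r^4),\qquad r\to\infty.
\]
\end{theorem}

The right side is asymptotic to the integral of \eqref{eq:profile} over $\{|z|>r\}$.

We follow the lattice strategy of \cite{CC,Ioffe}: cut the curve at bridge points, and show that pieces without such points decay at a strictly faster rate. Bridge points of half-plane $\SLE_{8/3}$ and a local time on them were constructed by Alberts and Duminil-Copin \cite{ADC}. The main difficulty is that the continuum has no substitute at hand for the product form of the lattice weights. We supply one in Section \ref{sec:connectors}, by lifting the curve to a covering surface on which its past creates no narrow corridors.

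\section{Inputs and notation}

Curves are simple and are considered up to reparametrization. The \emph{height} of a point is its imaginary part. We write $|\mu|$ for the mass of a measure and $\mu[F]$ for $\int F\,d\mu$. Positive constants $c,C$ may change from line to line.

Let $D$ be a simply connected hyperbolic domain, either in $\hC$ or spread over $\hC$ by a locally conformal projection. Let $p$ be a prime end, and let $q$ be another prime end or an interior point. Our marked prime ends are points of horizontal boundary lines or tips of slits. At the tip of a slit $\eta$, the normal derivative $\partial_n$ is taken in the coordinate that maps $\hC\setminus\eta$ onto the exterior of the unit disk and fixes $\infty$. Let $g_D$ be the Green function, $P_D(\cdot,p)=\partial_ng_D(\cdot,p)$, and $H_D(p,q)=\partial_n\partial_ng_D(p,q)$. Put
\begin{equation}\label{eq:Z}
 Z_D(p,q)=\begin{cases}H_D(p,q)^{5/8},&q\text{ a prime end},\\ P_D(q,p)^{5/8}\crad_D(q)^{-5/48},&q\in D.\end{cases}
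\end{equation}
Let $\mu_D(p,q)$ be $Z_D(p,q)$ times the law of chordal or radial $\SLE_{8/3}$ from $p$ to $q$. We use the following known facts.

\emph{Restriction} \cite{LSWres}, \cite[Chapter 6]{LawlerBook}. If $D'\subset D$ is simply connected and agrees with $D$ near $p$ and $q$, then $\mu_{D'}(p,q)$ is the restriction of $\mu_D(p,q)$ to curves in $D'$. The chordal measure is reversible. For a multiply connected planar domain, $\mu_D(p,q)$ is the $\sigma$-finite measure obtained by patching together those of its simply connected subdomains \cite{LawlerMult}.

\emph{Markov property and change of target.} Stop the curve when it first hits a given closed set, before it reaches $q$. Let $\eta$ be the stopped arc and $\sigma$ the remainder. Then
\begin{equation}\label{eq:markov}
 \mu_D(p,q)(d\eta\,d\sigma)=\rho_p(d\eta)\,\mathbf 1_{\{\eta\subset D\}}\,\mu_{D\setminus\eta}(\tip\eta,q)(d\sigma),
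\end{equation}
where $\rho_p$ does not depend on $q$, nor on $D$ away from $p$. Independence of $q$ expresses that ratios of the quantities \eqref{eq:Z} are the local martingales which change the target \cite[Theorems 3 and 6]{SW}. Independence of $D$ is restriction.

\emph{Whole-plane SLE.} The measure $\sW(z)$ is reversible \cite{ZhanRev}. It satisfies \eqref{eq:markov} with $D=\hC$, $p=0$, $q=z$, and a measure $\rho_0$ that does not depend on $z$. Indeed, the martingale $Z_{\hC\setminus\eta}(\tip\eta,z')/Z_{\hC\setminus\eta}(\tip\eta,z)$ tends to $(|z|/|z'|)^{5/24}$ as $\eta$ shrinks to $0$.

\emph{Natural length} \cite{LR,ZhanLoop}. The Minkowski content measure is determined by the trace, has no atoms, and charges every subarc. It transforms with the factor $|f'|^{4/3}$ under a conformal map $f$. In particular, $\ell$ is additive under concatenation. For chordal SLE, its mean density is
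\begin{equation}\label{eq:green}
 c\,\crad_D(\zeta)^{-2/3}\sin^2\arg\varphi(\zeta),
\end{equation}
where $\varphi$ maps $(D,p,q)$ to $(\HH,0,\infty)$. The length is also finite near interior endpoints \cite{MZ}. On a spread domain, length is measured through the projection.

For $z$ of height $y>0$, we use $\sW(z)$ and three further measures on curves from $0$ to $z$:
\[
 \sB(z)=\mu_{\{0<\Im<y\}}(0,z),\qquad \sA(z)=\mu_\HH(0,z),\qquad
 \sA^*(z)=\rho_0(d\eta)\,\mu_{\{\Im<y\}\setminus\eta}(\tip\eta,z).
\]
In the last formula, $\eta$ is stopped on a small circle about $0$; by \eqref{eq:markov} the radius is irrelevant. For $\sM\in\{\sB,\sA,\sA^*,\sW\}$, put $\sM_y=\int_\RR\sM(x+iy)\,dx$ and $\sM=\int_0^\infty\sM_y\,dy$. Let $h$ be the height of the terminal point. All four measures are homogeneous under dilations, and $\sW$ has degree $43/24$. From \eqref{eq:Z},
\begin{equation}\label{eq:masses}
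 |\sB_y|=cy^{-1/4},\qquad |\sA_y|=cy^{13/48}.
\end{equation}

\section{The local time on bridge heights}

We need a version of the local time of \cite{ADC} that is common to all four measures. We build it from the same window events.

\begin{proposition}\label{prop:local}
Under each $\sM_y$, almost every curve $\gamma$ carries a finite atomless measure $\Lambda$ on $(0,y)$ with the following properties.
\begin{enumerate}
\item[(a)] For open $I\subset(0,y)$, the mass $\Lambda(I)$ is a fixed measurable function of $\gamma\cap\{\Im\in I\}$. It is covariant under translations and half-turns, and dilation by $r$ multiplies it by $r^{3/4}$.
\item[(b)] For $\Lambda$-a.e.\ $v$, the curve meets $\{\Im=v\}$ exactly once. Let $\gamma_v^-,\gamma_v^+$ be the two resulting parts, translated to start at $0$. If $(\sM,\sM^-,\sM^+)$ is $(\sB,\sB,\sB)$, $(\sA,\sB,\sA)$ or $(\sW,\sA^*,\sA)$, then for all $F\ge0$,
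\begin{equation}\label{eq:palm}
 \sM\Bigl[\int F(\gamma_v^-,\gamma_v^+)\,\Lambda(dv)\Bigr]=(\sM^-\otimes\sM^+)[F].
\end{equation}
\item[(c)] For a constant $c_*>0$, the measure $\sA_y^*$ is $c_*$ times the image of $\sA_y$ under reversal and a half-turn.
\end{enumerate}
\end{proposition}

\begin{proof}
First let $D\subset\CC$ be bounded and simply connected, with $\Im p<\Im q$. Let $w$ range over a compact set of points of $D$ whose heights are strictly between those of $p$ and $q$. Constants may depend on $D,p,q$ and this set. Remove from $D$ the horizontal line through $w$, and let $D^-(w)$ and $D^+(w)$ be the components just below and above $w$. Let $D_\eps(w)$ be their union with the window $(w-\eps,w+\eps)$. We set $Z=0$ when a marked point does not belong to the relevant domain or its boundary. The small-aperture formula gives, with an absolute constant $c_0$,
\begin{equation}\label{eq:aperture}
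 Z_{D_\eps(w)}(p,q)=c_0\eps^{5/4}Z_{D^-(w)}(p,w)Z_{D^+(w)}(w,q)\,(1+O(\eps)).
\end{equation}
To recall the reason, a positive harmonic function vanishing on a horizontal segment through $w$ is linear in the height near $w$, up to a relative error of the order of the distance to $w$. Comparison with the explicit solution in the doubly slit plane shows that the flux through the window is a constant times $\eps^2$ times the incoming normal derivative, up to a factor $1+O(\eps)$.

Now take two windows at $w,w'$, of half-widths $\eps$ and $\eps'\in[\eps/2,\eps]$, and remove the rest of both lines. If $|\Im w-\Im w'|\ge\sqrt\eps$, the formula applies at each window with relative error $O(\sqrt\eps)$. In all cases the resulting partition function is at most
\begin{equation}\label{eq:two}
 C\eps^{5/2}(|w-w'|\vee\eps)^{-5/4}.
\end{equation}
For $|w-w'|\le8\eps$, one window already gives this bound. Otherwise a Brownian path from $p$ to $q$ must reach the lower window, travel to distance $|w-w'|/2$ from it, reach the upper window, and get away again. These steps cost $O(\eps)$, $O(\eps/|w-w'|)$, $O(\eps/|w-w'|)$ and $O(\eps)$, and we raise the product to the power $5/8$.

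Define
\[
 \Lambda_\eps(dw)=c_0^{-1}\eps^{-5/4}\,\mathbf 1\bigl\{\varnothing\ne\gamma\cap\{\Im=\Im w\}\subset(w-\eps,w+\eps)\bigr\}\,d^2w.
\]
Let $f$ be continuous and supported in our compact set. By restriction and the two-window estimates, $\mu_D(p,q)[\Lambda_\eps(f)\Lambda_{\eps'}(f)]$ equals a constant independent of $\eps,\eps'$, up to an error $O(\eps^{3/8})$. The error comes from integrating \eqref{eq:two} over $|\Im w-\Im w'|<\sqrt\eps$. Hence $\Lambda_\eps(f)$ converges in $L^2$, and almost everywhere along $\eps=2^{-n}$. The limit is a measure $\widetilde\Lambda$ carried by $\gamma$, and we let $\Lambda$ be its image under $\Im$. Property (a) follows from the definition of $\Lambda_\eps$. By \eqref{eq:two}, the second moment of $\widetilde\Lambda$ has a locally integrable density, so $\Lambda$ has no atoms.

By \eqref{eq:aperture}, the mean of $\widetilde\Lambda$ is $Z_{D^-(w)}(p,w)Z_{D^+(w)}(w,q)\,d^2w$. The same formula holds in every simply connected $D'\subset D$ that agrees with $D$ near $p,q$, and $\widetilde\Lambda$ does not depend on the domain. By restriction, the two sides of
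\begin{equation}\label{eq:palmD}
 \mu_D(p,q)(d\gamma)\,\widetilde\Lambda(dw)=\bigl(\mu_{D^-(w)}(p,w)\oplus\mu_{D^+(w)}(w,q)\bigr)(d\gamma)\,d^2w
\end{equation}
agree on all sets $\{\gamma\subset D',\,w\in E\}$; here $\oplus$ denotes concatenation. These sets form a generating $\pi$-system, so \eqref{eq:palmD} holds.

Almost every curve under $\sB(z)$ or $\sA(z)$ lies in one of countably many bounded simply connected subdomains. The same is true under $\sW(z)$ and $\sA^*(z)$, after conditioning on a small initial arc. Thus $\Lambda$ is defined for all four measures, and \eqref{eq:palmD} gives (b).

Reversal followed by a half-turn preserves $\sW$. Applying this symmetry to \eqref{eq:palm} and separating variables shows that $\sA^*$ is a multiple of the image of $\sA$. Scaling gives (c) for each $y$. Finally, \eqref{eq:palm} and \eqref{eq:masses} show that the total mass of $\Lambda$ has finite integral under each $\sM_y$.
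\end{proof}

A general description of reversed radial SLE, related to (c), is given in \cite{FL}.

\section{Exposed tips and long connectors}\label{sec:connectors}

\begin{lemma}\label{lem:segment}
Suppose that the prime ends $p,q$ of a bounded simply connected domain $V$ are joined by a straight crosscut $J$. Then chordal SLE from $p$ to $q$ has mean length at most $C\int_V\dist(\zeta,J)^{-2/3}\,d^2\zeta$.
\end{lemma}

\begin{proof}
Put $d_1=\dist(\zeta,\partial V)$ and $d_2=\dist(\zeta,J)$. Brownian motion from $\zeta$ can reach one of the two boundary arcs between $p$ and $q$ only by crossing $J$. By Beurling's estimate, $\sin^2\arg\varphi(\zeta)\le C(1\wedge d_1/d_2)$. So \eqref{eq:green} is at most $Cd_1^{-2/3}(1\wedge d_1/d_2)\le Cd_2^{-2/3}$.
\end{proof}

Call an arc $\eta$ with tip $w$ \emph{exposed} if it starts outside $B(w,1)$ and stays strictly below the height of $w$ until its end. Let $U$ be the component of $B(w,1/4)\setminus\eta$ that contains the upper half-disk. Let $v_\eta$ be the harmonic measure of $\partial B(w,1/4)$ in $U$, and put
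\[
 \omega(\eta)=\bigl(\partial_nv_\eta(\tip\eta)\bigr)^{5/8}.
\]
We use the mirror-image definitions for descending arcs. The next two lemmas show that $\omega(\eta)$ captures the dependence on $\eta$, with constants that are uniform over all exposed arcs.

\begin{lemma}\label{lem:close}
Let $\eta$ be exposed with tip $w$, and let $w'=w+x+i/2$ with $|x|\le1/8$. Let $V$ be the component of $(B(w,1)\cap\{\Im<\Im w'\})\setminus\eta$ containing the open segment from $w$ to $w'$. Then
\[
 \mu_V(\tip\eta,w')[e^{-\ell}]\ge c\,\omega(\eta).
\]
\end{lemma}

\begin{proof}
The domain $V$ is simply connected. By Lemma \ref{lem:segment} and Jensen's inequality, it suffices to prove $Z_V(\tip\eta,w')\ge c\,\omega(\eta)$. We use a reflection argument; a discrete estimate of this kind appears in \cite{Masson}.

Take $w=0$, $\zeta=i/8$, and $z=i\eps$ with $\eps<1/32$. Extend $g_U$ by zero. The function $y\mapsto g_U(z,y)-g_U(z,\bar y)$ is superharmonic in the upper half-disk and has zero boundary values, so it is nonnegative. Fix a smooth $f\ge0$ that vanishes on $B(0,1/8)$ and equals $1$ outside $B(0,3/16)$. Dynkin's formula gives
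\[
 v_\eta(z)\le C\int g_U(z,y)|\Delta f(y)|\,d^2y
 \le C\int_{\HH\cap\{1/8<|y|<3/16\}}g_U(z,y)\,d^2y\le Cg_U(z,\zeta).
\]
The last step uses the Poisson representation of the positive harmonic function $g_U(z,\cdot)$ in $\HH\cap\{1/16<|y|<1/4\}$. Letting $\eps\downarrow0$, we obtain
\[
 \partial_nv_\eta(\tip\eta)\le CP_U(\zeta,\tip\eta)\le CP_V(\zeta,\tip\eta)\le CH_V(\tip\eta,w'),
\]
where the final inequality follows from Harnack's inequality and Hopf's lemma.
\end{proof}

\begin{lemma}\label{lem:connector}
Consider either of the following situations.
\begin{enumerate}
\item[(i)] $D$ is a horizontal strip minus two exposed arcs. The arc $\eta_1$ rises from the lower side to height $a$, the arc $\eta_2$ descends from the upper side to height $a+1$, and each spans a height of at least $2$. Their tips are $w_1,w_2$, and $\omega_j=\omega(\eta_j)$.
\item[(ii)] $D$ is $\hC\setminus\eta_1$ or $\HH\setminus\eta_1$, where $\eta_1$ is exposed and rises from $0$ to a tip $w_1$ of height $a\ge2$. The point $w_2$ has height $a+3$. We put $\omega_1=\omega(\eta_1)$ and $\omega_2=1$.
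\end{enumerate}
Let $\lambda=|w_1-w_2|$. There are absolute constants $c,C$ such that, for all $R\ge0$,
\[
 \mu_D(w_1,w_2)\bigl[e^{-\ell};\,\diam\ge R\bigr]\le C\omega_1\omega_2\,e^{-c(R\vee\lambda)}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: lifting.} Let $B_j$ be the closed disk of radius $1/4$ about $w_j$, and let $K=\partial D\cap(B_1\cup B_2)$. In case (ii), omit $B_2$. Let $\Sigma$ be the universal cover of the component of $\hC\setminus K$ containing $D$, with projection $\pi$. Identify $D$ with one of its lifts. It agrees with $\Sigma$ near the marked points, so $\mu_D\le\mu_\Sigma$ by restriction.

The last piece $\alpha$ of $\eta_1$ in $B_1$ has diameter at least $1/4$, and $g_\Sigma(x,y)\le g_{\hC\setminus\alpha}(\pi x,\pi y)$. This is at most $C$ when $\pi x\in\partial B_1$ and $|\pi y-w_1|\ge3/4$. Stopping Brownian motion on $\partial B_1$ and $\partial B_2$, and using $\crad_\Sigma(w_2)\ge1$ in case (ii), we get
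\begin{equation}\label{eq:Zsigma}
 Z_\Sigma(w_1,w_2)\le C\omega_1\omega_2.
\end{equation}

\emph{Step 2: crossing one shell.} Let $n\ge2$ be real, with $|n-\lambda|\ge2$. Let $E\supset E'$ be components of the preimages of $\{|z-w_1|>n\}$ and $\{|z-w_1|>n+1\}$. Let $T\le T'$ be the times at which SLE $\sigma$ in $\Sigma$ first hits their closures. We claim that, on $\{T<\infty\}$,
\begin{equation}\label{eq:step}
 \EE\bigl[e^{-\ell(\sigma[T,T'])};\,T'<\infty\,\big|\,\sigma[0,T]\bigr]\le1-c.
\end{equation}
The use of tips on concentric circles follows \cite{HY}.

Put $x=\sigma(T)$ and $\Sigma_T=\Sigma\setminus\sigma[0,T]$. The disk of radius $1/2$ about $\pi x$ misses $K$ and $w_2$, and we identify it with its lift at $x$. The curve crosses every circle about $x$ in this disk, but has not entered $E$. Let $\zeta_t\in E$ be the point at distance $t$ from $x$ along the outward normal. The arc $J$ of $\Sigma_T\cap\partial B(x,1/4)$ through $\zeta_{1/4}$ is a crosscut. It separates the tip from $E'$, since $E\setminus\overline{B(x,1/4)}$ is connected.

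Take a small $\eps$ and put $\zeta=\zeta_\eps$. Let $\varphi$ map $\Sigma_T$ onto $\HH$, with the tip sent to $0$, one end of $J$ sent to $\infty$, and $|\varphi(\zeta)|=1$. Three facts hold with constants independent of $\eps$.

First, $\Im\varphi(\zeta)\ge c$. With probability at least $c$, Brownian motion from $\zeta$ turns through the angle $7\pi/4$ about $x$, in either prescribed direction, within the annulus of radii $\eps/2$ and $2\eps$ and without turning back through $\pi/4$. Such a path meets the curve. Two such paths in opposite directions, stopped at the curve, separate the tip from $J$. They therefore end on different sides of $0$ in $\partial\HH$, and both sides have harmonic measure at least $c$.

Second, $\dist(0,\varphi(E'))\ge c\eps^{-1/2}$. By Beurling's estimate, Brownian motion from $\zeta$ hits $J$ with probability at most $C\sqrt\eps$. On the other hand, $\varphi(J)$ reaches $\infty$, so this probability is at least $c/(1+\dist(0,\varphi(J)))$.

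Third, $|(\pi\circ\varphi^{-1})'|\ge c\eps$ on $B(\varphi(\zeta),c)$. The disk $B(\zeta,\eps)$ lies in $\Sigma_T$. Brownian motion from $\partial B(\zeta,\eps/2)$ is killed before leaving $B(x,4\eps)$ with probability at least $c$. The maximum $g_0$ of $g_{\Sigma_T}(\zeta,\cdot)$ on that circle thus satisfies $g_0\le C+(1-c)g_0$. Hence $\eps\le\crad_{\Sigma_T}(\zeta)\le C\eps$. Now apply Koebe's theorems to $\varphi$ on $B(\zeta,\eps)$.

If $|\varphi(w_2)|\le\eps^{-1/4}$, then restriction and \eqref{eq:Z} show that the image curve reaches modulus $c\eps^{-1/2}$ with probability tending to zero uniformly as $\eps\downarrow0$. For small $\eps$, this gives \eqref{eq:step}.

Suppose instead that $|\varphi(w_2)|>\eps^{-1/4}$. For small $\eps$, by \eqref{eq:markov}, the law of the image curve stopped at modulus $2$ has density at least $1/2$ relative to chordal SLE from $0$ to $\infty$. With probability at least $c$, the latter has length at least $c$ in $B(\varphi(\zeta),c)$ by that time. The bound is uniform because $\varphi(\zeta)$ lies in a fixed compact subset of $\HH$. By the second and third facts, $\ell(\sigma[T,T'])\ge c\eps^{4/3}$ with probability at least $c$. Fixing $\eps$ proves \eqref{eq:step}.

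\emph{Step 3: distant targets.} For integers $2\le n\le\lambda-2$, choose the component that contains the target or has it on its boundary. These components are nested, and the curve must hit each of them. By \eqref{eq:Zsigma} and \eqref{eq:step}, $\mu_D[e^{-\ell}]\le C\omega_1\omega_2e^{-c\lambda}$. This proves the lemma when $R\le4\lambda+20$.

\emph{Step 4: long excursions.} Let $R>4\lambda+20$ and $R_0=\lambda+2$. Each component of the preimage of $\{|z-w_1|>R_0\}$ projects bijectively onto that disk of $\hC$; call it a sheet. A component $Q$ of $D\cap\{R_0<|z-w_1|<R_0+1\}$ lies in one sheet. Let $\Gamma_Q$ be the part of $Q$ at distance $R_0+1/2$ from $w_1$. Let $\mathcal E_Q$ be the event that the curve hits $\Gamma_Q$ and reaches distance $R/2$ from $w_1$ in the sheet of $Q$. These events cover $\{\diam\ge R\}$. Applying \eqref{eq:step} within one sheet gives
\begin{equation}\label{eq:Q1}
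 \mu_D[e^{-\ell};\mathcal E_Q]\le C\omega_1\omega_2e^{-cR}.
\end{equation}

To hit $\Gamma_Q$, Brownian motion from $\partial B_1$ must travel a distance $1/4$ inside $Q$. By the Ahlfors--Carleman estimate \cite{GM}, this has probability at most $Ce^{-c/\area Q}\le C(1\wedge\area Q)^4$. Decompose at the first visit to $\Gamma_Q$ and bound Green functions as in Step 1. We find that removing $\Gamma_Q$ from $D$ decreases $H_D$, or $P_D$ in case (ii), by at most
\[
 CR\,(\omega_1\omega_2)^{8/5}(1\wedge\area Q)^4.
\]
The factor $R$ absorbs the logarithmic growth of the Green function in case (ii). The map $t\mapsto t^{5/8}$ is subadditive, and removing $\Gamma_Q$ can only increase the factor $\crad^{-5/48}$. Restriction therefore gives
\begin{equation}\label{eq:Q2}
 \mu_D[\mathcal E_Q]\le CR\,\omega_1\omega_2(\area Q)^2.
\end{equation}
Take the geometric mean of \eqref{eq:Q1} and \eqref{eq:Q2}, and sum using $\sum_Q\area Q\le CR$.
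\end{proof}

\section{Separation of masses}

For an open set $I\subset\RR$, write
\[
 \sM_y\la I\ra=\sM_y\bigl[\exp\{-\ell-\Lambda(I\cap(0,y))\}\bigr].
\]
This quantity increases when $I$ shrinks. Put $b(y)=\sB_y\la\varnothing\ra$, $k(y)=\sB_y\la\RR\ra$, and $k_R(y)=\sB_y\la(R,y-R)\ra$. Thus $k_R(y)=b(y)$ for $y\le2R$.

\begin{lemma}\label{lem:cut}
Let $t\ge3$, $y-t\ge3$, and $I_R=I\setminus[t-R-2,t+R+2]$. Then
\begin{equation}\label{eq:cutB}
 \sB_y\la I\ra\le C\sum_{R=0}^\infty e^{-cR}\,\sB_t\la I_R\ra\,\sB_{y-t}\la I_R-t\ra.
\end{equation}
If $y\ge6$ and $t=y-5/2$, then, with the same notation,
\begin{equation}\label{eq:cutA}
 \sA_y\la I\ra\le C\sum_{R=0}^\infty e^{-cR}\,\sB_t\la I_R\ra,\qquad
 \sW_y\la I\ra\le C\sum_{R=0}^\infty e^{-cR}\,\sA^*_t\la I_R\ra.
\end{equation}
\end{lemma}

\begin{proof}
Under $\sB_y$, let $\eta_1$ be the curve stopped at height $t-1/2$, and let $\eta_2$ be its reversal stopped at height $t+1/2$. Let $\sigma$ be the connecting piece. By \eqref{eq:markov} and reversibility, the measure factors as
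\[
 \rho(d\eta_1)\,\rho(d\eta_2)\,\mu_D(\tip\eta_1,\tip\eta_2)(d\sigma)\,dx.
\]
Here $\eta_2$ is taken modulo horizontal translation, $x$ is the horizontal offset between the tips, and $D$ is as in Lemma \ref{lem:connector}(i).

On $\{R\le\diam\sigma<R+1\}$, the connector avoids the heights in $I_R$. By Proposition \ref{prop:local}(a), $\Lambda(I_R)$ is then a function of $\eta_1$ plus a function of $\eta_2$. Replace $\Lambda(I)$ by this smaller quantity, and integrate over $\sigma$ and $x$. Lemma \ref{lem:connector} bounds the contribution of these variables by $Ce^{-cR}\omega(\eta_1)\omega(\eta_2)$.

By Lemma \ref{lem:close}, each $\omega(\eta_j)$ is at most a constant times the $e^{-\ell}$-weighted mass of continuations of $\eta_j$ to height $t$ that stay within distance $1$ of its tip. These continuations also avoid the heights in $I_R$. Using \eqref{eq:markov} to reassemble the two curves gives \eqref{eq:cutB}.

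For \eqref{eq:cutA}, stop only the forward curve, at height $y-3=t-1/2$. Discard the local time above height $t-R-2$, apply Lemma \ref{lem:connector}(ii) to the remainder, and continue $\eta_1$ to height $t$ in the same way.
\end{proof}

\begin{proposition}\label{prop:gap}
There are $m,\delta\in(0,\infty)$ with the following properties.
\begin{enumerate}
\item[(a)] $ce^{-my}\le b(y)\le Ce^{-my}$ for $y\ge3$.
\item[(b)] $\sA_y\la\varnothing\ra+\sW_y\la\varnothing\ra\le Ce^{-my}$ for $y>0$.
\item[(c)] $\int_0^\infty e^{(m+\delta)y}\,\sM_y\la\RR\ra\,dy<\infty$ for $\sM\in\{\sB,\sA,\sW\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{The mass.} Restricting to the rectangle $(-1,1)\times(0,y)$ and using Lemma \ref{lem:segment} and Jensen's inequality gives $b(y)\ge e^{-Cy}$ for $y\ge1$. Also, $b(y)\le Cy^{-1/4}$ by \eqref{eq:masses}. With $I=\varnothing$, \eqref{eq:cutB} reads
\begin{equation}\label{eq:sub}
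 b(y+y')\le Cb(y)b(y'),\qquad y,y'\ge3.
\end{equation}
By subadditivity, $m=-\lim y^{-1}\log b(y)$ exists, and $b(y)\ge ce^{-my}$ for $y\ge3$. The two preceding bounds show that $0<m<\infty$.

Since $\Lambda$ is finite and atomless,
\begin{equation}\label{eq:first}
 1=e^{-\Lambda(0,h)}+\int_0^he^{-\Lambda(0,v)}\,\Lambda(dv).
\end{equation}
Together with \eqref{eq:palm}, this gives $b=k+k*b$ almost everywhere. The integral $\int e^{uy}b(y)\,dy$ is finite for $u<m$ and tends to infinity as $u\uparrow m$. It follows that $e^{my}k(y)$ is a probability density and that $e^{my}b(y)$ is its renewal density. The latter has bounded integrals over unit intervals. Averaging $b(y)\le Cb(t)b(y-t)$ over $t\in[3,4]$ now gives the upper bound in (a).

\emph{Removing the ends of a bridge.} We have
\[
 e^{\Lambda(0,R)}=1+\int_0^Re^{\Lambda(0,v)}\,\Lambda(dv),
\]
and a similar identity at the upper end. Multiply these by $e^{-\ell-\Lambda(0,h)}$ and apply \eqref{eq:palm} twice. Almost everywhere on $(2R,\infty)$, the result is
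\[
 k_R=(\delta_0+b\mathbf 1_{(0,R)})*k*(\delta_0+b\mathbf 1_{(0,R)}),
\]
where $\delta_0$ is the unit mass at $0$. Hence, for $\theta\ge0$,
\begin{equation}\label{eq:kR}
 \int_0^\infty e^{(m+\theta)y}k_R(y)\,dy\le C(1+R)^2e^{2\theta R}\int_0^\infty e^{(m+\theta)y}k(y)\,dy.
\end{equation}
Taking $\theta=0$ shows that $\liminf_{y\to\infty}e^{my}k_R(y)=0$ for every $R$.

\emph{The gap for bridges.} Let $\eps\in(0,1)$ and $R_0\ge3$ be parameters. Choose $L\ge R_0$ with $k_{R_0+2}(L)\le\eps e^{-mL}$. For $y\in[nL,(n+1)L)$ with $n\ge2$, apply \eqref{eq:cutB} successively at the heights $L,2L,\dots,(n-1)L$. This bounds $k(y)$ by a sum over $R_1,\dots,R_{n-1}$ of $C^ne^{-c\sum R_i}$ times a product over $n$ blocks. In each block we may replace the set of heights by the smaller set
\[
 I^*=\RR\setminus\bigcup_i[iL-R_i-2,\,iL+R_i+2].
\]

By (a), a block of height $l$ contributes at most $Ce^{-ml}$. Call one of the first $n-1$ blocks \emph{clean} if $I^*$ contains all its heights farther than $R_0+2$ from its ends. A clean block contributes at most $\eps e^{-mL}$. The $i$th cut spoils no block if $R_i\le R_0$. Otherwise it spoils at most $2(1+R_i/L)\le4R_i/R_0$ blocks. Therefore
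\[
 e^{my}k(y)\le C_1^n\,\eps^{n-1}\Bigl(\sum_{R=0}^\infty e^{-cR}\eps^{-4R/R_0}\Bigr)^{n-1},
\]
where $C_1$ and $c$ do not depend on $\eps,R_0,L$. Choose $\eps$ so that $C_1\eps\sum_Re^{-cR/2}\le1/2$. Next choose $R_0$ so that $\eps^{-4/R_0}\le e^{c/2}$, and then choose $L$. We obtain $k(y)\le C2^{-y/L}e^{-my}$ for large $y$. This proves (c) for $\sB$.

\emph{Free ends.} Apply \eqref{eq:cutA} once for $\sA$. For $\sW$, apply it, reverse the curve using Proposition \ref{prop:local}(c), and apply it again. For $y\ge9$,
\[
 \sA_y\la\RR\ra\le C\sum_Re^{-cR}k_{R+2}(y-5/2),\qquad
 \sW_y\la\RR\ra\le C\sum_{R,R'}e^{-c(R+R')}k_{R+R'+2}(y-5).
\]
By \eqref{eq:kR}, these bounds give (c) on $[9,\infty)$ for small $\delta$. The same argument with $I=\varnothing$ gives (b) on $[9,\infty)$.

It remains to bound the two functions in (b) for $y<9$. For $\sA$, use \eqref{eq:masses}. For $\sW$, note that $G_1(r)$ is decreasing in $r>0$ and
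\begin{equation}\label{eq:projection}
 \overline G(y):=\sW_y\la\varnothing\ra=\int_\RR G_1\bigl(\sqrt{x^2+y^2}\bigr)\,dx\ge2G_1\bigl(\sqrt{1+y^2}\bigr).
\end{equation}
Thus $G_1(r)\le Ce^{-mr}$ for large $r$. Since $G_1(r)\le r^{-5/24}$, the function $\overline G$ is bounded.
\end{proof}

\section{The isolated pole and the saddle point}

Define
\[
 \widehat\sM(u,s)=\sM[e^{uh-s\ell}],\qquad \sM^\circ(u,s)=\sM[e^{uh-s\ell-\Lambda(0,h)}].
\]

\begin{proposition}\label{prop:pole}
There are $\delta,\tau_0>0$ and a function $a(s)$, analytic near $1$ with $a(1)>0$, such that, uniformly in $y\ge0$ and $s=1+i\tau$ with $\tau\in\RR$,
\begin{equation}\label{eq:T}
 T(y,s):=\sW\bigl[(h-y)_+e^{-s\ell}\bigr]=a(s)e^{-ms^{3/4}y}\,\mathbf 1_{\{|\tau|\le\tau_0\}}+O\bigl(e^{-(m+\delta)y}\bigr).
\end{equation}
\end{proposition}

\begin{proof}
For real $s\le1$, dilate by $s^{3/4}$. This replaces $s\ell$ by $\ell$ and $\Lambda$ by $s^{-9/16}\Lambda\ge\Lambda$. For real $u$, it follows that $\sM^\circ(u,s)$ is at most a power of $s$ times $\sM^\circ(us^{-3/4},1)$. By Proposition \ref{prop:gap}(c), the functions $\sB^\circ,\sA^\circ,\sW^\circ$ are therefore bounded and analytic on $\{\Re u<m+\delta_1,\ \Re s>1-\delta_1\}$ for some $\delta_1>0$.

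Combining \eqref{eq:first} with Proposition \ref{prop:local} gives
\[
 \widehat\sB=\sB^\circ+\sB^\circ\widehat\sB,\qquad
 \widehat\sA=\sA^\circ+\sB^\circ\widehat\sA,\qquad
 \widehat\sW=\sW^\circ+c_*\sA^\circ\widehat\sA.
\]
For $\Re u<m$ and $\Re s=1$, all terms are finite, and
\begin{equation}\label{eq:OZ}
 \widehat\sW=\sW^\circ+\frac{c_*(\sA^\circ)^2}{1-\sB^\circ}.
\end{equation}
For real $s$ near $1$, scaling and Proposition \ref{prop:gap}(a) show that $\widehat\sB(u,s)$ is finite for $u<ms^{3/4}$ and diverges as $u\uparrow ms^{3/4}$. Hence $\sB^\circ(ms^{3/4},s)=1$, first for real and then for complex $s$ near $1$. Since $\partial_u\sB^\circ(m,1)>0$, these are the only zeros of $1-\sB^\circ$ near $(m,1)$, and they are simple.

Let $\nu$ be the law of $(h,\ell)$ under the probability measure $e^{mh-\ell-\Lambda(0,h)}\sB$. Under $\sB$, the pair $(h,\ell/h^{4/3})$ has a product distribution whose first factor is absolutely continuous. For fixed $l,l'>0$, the map
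\[
 (h,h')\longmapsto\bigl(h+h',\ lh^{4/3}+l'h'^{4/3}\bigr)
\]
has nonzero Jacobian almost everywhere. Thus $\nu*\nu$ has a density on $\RR^2$. By the Riemann--Lebesgue lemma, $|\sB^\circ|$ is bounded away from $1$ on $\{\Re u=m,\ \Re s=1\}$ outside any neighborhood of $(m,1)$. This bound persists when $\Re u$ is changed slightly, because $\partial_u\sB^\circ$ is bounded there.

For $0<u_0<m$,
\[
 T(y,s)=\frac1{2\pi i}\int_{\Re u=u_0}e^{-uy}\,\widehat\sW(u,s)\,\frac{du}{u^2}.
\]
Choose $\delta_2>0$ small, and then $\tau_0$ so small that $\Re(ms^{3/4})<m+\delta_2/2$ for $|\tau|\le\tau_0$. For these $\tau$, use \eqref{eq:OZ} to move the contour to $\Re u=m+\delta_2$. It crosses only the pole $u=ms^{3/4}$, which gives the main term, with
\[
 a(1)=\frac{c_*\sA^\circ(m,1)^2}{m^2\,\partial_u\sB^\circ(m,1)}>0.
\]
For $|\tau|>\tau_0$, move the contour to $\Re u=m+\delta$ with $\delta\le\delta_2$ small enough that no pole is crossed. In both cases, the right side of \eqref{eq:OZ} is uniformly bounded on the new contour.
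\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mass}]
We have $T(y,1)=\int(y'-y)_+\overline G(y')\,dy'$, where $\overline G$ is decreasing by \eqref{eq:projection}. A normalized second difference of $T(\cdot,1)$ is a local average of $\overline G$. Taking the step $e^{-\delta y/3}$ and using \eqref{eq:T}, we get
\[
 \overline G(y)=a(1)m^2e^{-my}\bigl(1+O(e^{-\delta y/3})\bigr).
\]
Integrating \eqref{eq:projection} once more gives
\[
 \int_\RR\overline G\bigl(\sqrt{x^2+r^2}\bigr)\,dx=2\pi\int_r^\infty G_1(t)\,t\,dt.
\]
The same two relations hold when $G_1(r)$ and $\overline G(y)$ are replaced by $K_0(mr)$ and $(\pi/m)e^{-my}$. With $A=a(1)m^3/\pi$, it follows that
\[
 \int_r^\infty G_1(t)\,t\,dt=\bigl(1+O(e^{-\delta r/3})\bigr)\int_r^\infty AK_0(mt)\,t\,dt.
\]
Since $G_1$ is decreasing, first differences with step $e^{-\delta r/6}$ give the theorem for $s=1$, with a smaller $\delta$. Finally, $G_s(z)=s^{5/32}G_1(s^{3/4}z)$.
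\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fisher}]
Put
\[
 J(y,t)=\sW[(h-y)_+(t-\ell)_+]=\frac1{2\pi}\int_\RR e^{st}\,T(y,s)\,\frac{d\tau}{s^2},\qquad s=1+i\tau.
\]
When $t=3my/4$,
\[
 st-ms^{3/4}y=-\frac{my}4-\frac{3m}{32}\,y\tau^2+O(y|\tau|^3).
\]
By \eqref{eq:T} and Laplace's method, $J(y,3my/4)\sim cy^{-1/2}e^{-my/4}$. Scaling gives
\[
 J(\lambda y,\lambda^{4/3}t)=\lambda^{33/8}J(y,t),\qquad \lambda>0.
\]
Choose $y=(3m/4)^3r^4$. Then $t=(3mr/4)^4$, $y=rt^{3/4}$, and $my/4=\beta r^4$. We conclude that
\begin{equation}\label{eq:J}
 J(r,1)\sim c\,r^{-115/8}e^{-\beta r^4}.
\end{equation}

The disintegration preceding \eqref{eq:X} shows that $J(r,1)=cr\,\EE\chi(|X|/r)$, where
\[
 \chi(x)=\int_0^1(1-l)\,l^{11/32}\int_0^{2\pi}\bigl(l^{3/4}x\sin\theta-1\bigr)_+\,d\theta\,dl.
\]
The function $\chi$ is nondecreasing and vanishes for $x\le1$. Moreover, $\chi(1+\eps)\sim c\eps^{7/2}$ as $\eps\downarrow0$, and $\chi(1+\eps)\le C\eps^{7/2}$ for all $\eps>0$. With $\psi(r)=r^{-11/8}e^{-\beta r^4}$, \eqref{eq:J} becomes
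\begin{equation}\label{eq:chi}
 \EE\chi(|X|/r)\sim c\,r^{-14}\psi(r).
\end{equation}
Markov's inequality and \eqref{eq:chi} at $r-r^{-3}$ give $\PP\{|X|>r\}\le C\psi(r)$ for large $r$.

Let $\nu_r$ be the law of $4\beta r^3(|X|-r)$, divided by $\psi(r)$. For each fixed $v_0$ and all large $r$, the last bound gives $\nu_r(v,\infty)\le C(v_0)e^{-v}$ for $v\ge v_0$. Thus the measures $\nu_r$ have vague subsequential limits, with uniformly controlled upper tails. Apply \eqref{eq:chi} at $r+x/(4\beta r^3)$. Every limit $\nu_\infty$ satisfies
\[
 \int(v-x)_+^{7/2}\,\nu_\infty(dv)=c'e^{-x},\qquad x\in\RR,
\]
with the same constant $c'>0$. Integrating against $(x-x')_+^{-1/2}\,dx$ and differentiating five times in $x'$ gives $\nu_\infty(dv)=Ce^{-v}\,dv$, with $C$ determined by $c'$. Hence $\PP\{|X|>r\}/\psi(r)=\nu_r(0,\infty)\to C$.
\end{proof}

\section{Consequences and scope}

\begin{corollary}[Short curves]
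As $t\downarrow0$, the natural length of whole-plane $\SLE_{8/3}$ from $0$ to $1$ satisfies
\[
 \PP\{\xi\le t\}\sim C\,t^{19/8}\exp(-\beta t^{-3}).
\]
\end{corollary}

\begin{proof}
By \eqref{eq:X}, the left side is a constant times $\EE[|X|^{-43/24};\,|X|\ge t^{-3/4}]$. By Theorem \ref{thm:fisher}, given $|X|\ge r$, the ratio $|X|/r$ tends to $1$ in probability. Take $r=t^{-3/4}$.
\end{proof}

The next statement is a sharp form of Pincus's scaling law \cite{Pincus} for a polymer pulled by its ends.

\begin{corollary}[Stretching]
As $u\to\infty$,
\[
 \EE\bigl[e^{u\Re X}\bigr]\sim C\,u^{-11/24}\exp\bigl((u/m)^{4/3}\bigr).
\]
\end{corollary}

\begin{proof}
By rotation invariance, the left side is $1+\int_0^\infty uI_1(ur)\,\PP\{|X|>r\}\,dr$, where $I_1(x)\sim e^x/\sqrt{2\pi x}$ is the modified Bessel function. The maximum of $ur-\beta r^4$ equals $(u/m)^{4/3}$ and is attained at $r=(u/4\beta)^{1/3}$. Theorem \ref{thm:fisher} and Laplace's method give the claim.
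\end{proof}

\begin{remark}
Theorem \ref{thm:fisher} establishes \eqref{eq:profile} in integrated form. This determines the asymptotic mass of every annulus $\{r<|z|<r+\eps r^{-3}\}$ with $\eps>0$ fixed, but we do not prove pointwise asymptotics for a density. The constants $m$ and $A$ are not evaluated. The results concern the continuum curve, and no convergence of the lattice walk is assumed or claimed.
\end{remark}

\section*{Use of artificial intelligence}
This manuscript, including its proofs, was written by an AI system. It has not been checked by a human reader.

\end{document}
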